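# When do the Nil groups of a finite group vanish?

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$, automorphism $\alpha$, prime $p$ and integer $n$, we determine whether the Nil group $NK_n(\mathbb ZG,\alpha)$ has $p$-torsion. In particular, $NK_0$ and $NK_1$ vanish exactly when $|G|$ is square-free, and $NK_n(\mathbb ZG)\neq0$ for all $n\ge2$ and $G\ne1$. This decides which virtually cyclic groups have finitely generated $K_n$, and which hyperbolic groups have finitely generated Whitehead group.

## 1. Introduction

Let $G$ be a finite group, $\alpha$ an automorphism of $G$, and $\Gamma=G\rtimes_\alpha\mathbb Z$. The Farrell Nil groups are
$$NK_n(\mathbb ZG,\alpha)=\ker\big(K_n(\mathbb ZG_\alpha[t])\to K_n(\mathbb ZG)\big).$$
For $\alpha=\mathrm{id}$ they are the Bass Nil groups $NK_n(\mathbb ZG)$. They are summands of $K_n(\mathbb Z\Gamma)$, and they enter the $K$-theory of general group rings through the Farrell–Jones conjecture.

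### Previous results

These groups vanish for $n<0$ [FJ]. They commute with localization of $\mathbb Z$, so they are torsion and involve only primes dividing $|G|$ [Gr]. Chinburg, Pappas and Taylor, with an appendix by Morrow, recently proved that they have finite exponent [CPT]. With [LPW], this shows that each is a countably infinite sum of copies of one finite group. It leaves open when that finite group is zero. The best results I know on this question are the following.

- For $n\le1$ and $|G|$ square-free, the groups vanish. This is due to Harmon [Ha], and to Juan-Pineda and Ramos [JR] in the twisted case. Hambleton and Lück proved a $p$-local version of Harmon's theorem [HL].
- Nonvanishing for $n\le 1$ was known for particular groups, by Martin [Ma] and Weibel [W1]. The converse of Harmon's theorem for $NK_1$ of *abelian* groups is proved in [SH, Theorem C].
- Juan-Pineda proved $NK_2(\mathbb ZG)\neq0$ for a large class of groups [JP]. The group $C_p$ is accessible in all degrees through work of Land–Tamme and Krause–Nikolaus [LT2].

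### New results

For a prime $p$, define $e_p(\Gamma)$ as follows.

- If $p\nmid|G|$, put $e_p=\infty$.
- If $p^2$ divides $|G|$, put $e_p=0$.
- If a Sylow $p$-subgroup $P$ has order $p$, let $W=N_\Gamma(P)/P$, with conjugation character $\omega:W\to\operatorname{Aut}(P)=\mathbb F_p^\times$. Put
$$e_p=\min\{\,|\omega(C_W(\gamma))| : \gamma\in\ker\omega\text{ of infinite order}\,\}.$$
This number divides $p-1$.

**Theorem A.** *The group $NK_n(\mathbb ZG,\alpha)_{(p)}$ is zero if $n<2e_p(\Gamma)$ and infinite if $n\ge 2e_p(\Gamma)$.*

For example, if $\alpha\in\operatorname{Aut}(C_p)$ has order $e$, then $NK_n(\mathbb ZC_p,\alpha)\ne0$ exactly when $n\ge2e$.

**Corollary B.**

1. *For $n=0$ or $1$ and any $\alpha$, we have $NK_n(\mathbb ZG,\alpha)=0$ if and only if $|G|$ is square-free.*
2. *For each $n\geq2$, we have $NK_n(\mathbb ZG)=0$ if and only if $G=1$.*

**Theorem C.** *Suppose $G$ has an element of order $p^a$ with $a\ge2$. For every $j\ge0$, the groups $NK_{2j}(\mathbb ZG)$ and $NK_{2j+1}(\mathbb ZG,\alpha)$ contain elements of order $p^{(a-1)(j+1)-v_p(j!)}$.*

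These orders are unbounded in $j$. So the exponent bounds of [CPT] cannot be made independent of $n$.

**Corollary D.**

1. *Let $\Delta$ be infinite virtually cyclic, and let $\Gamma$ be its largest subgroup of the form (finite)$\rtimes\mathbb Z$. Then $K_n(\mathbb Z\Delta)$ is finitely generated if and only if $n<2\min_p e_p(\Gamma)$.*
2. *Let $\Delta$ be word hyperbolic. Then $\mathrm{Wh}(\Delta)$ is finitely generated if and only if $\Delta$ contains neither $\mathbb Z\times C_{p^2}$ nor $\mathbb Z\times C_p\times C_p$ for any prime $p$. The same criterion holds for $\widetilde K_0(\mathbb Z\Delta)$.*

The classification of finite simple groups enters once, through [FJL]. It is needed only when $n\ge2p$ and the Sylow $p$-subgroup is nonabelian of exponent $p$.

### Method

The twisted setting is suggested by work of Bohmann, Gerhardt, Krulewski, Petersen and Yang [BGKPY]. They treat twisted topological Hochschild homology as a tower whose cyclotomic structure raises the twist to its $p$-th power. They organize its higher homotopy by the operators of a Witt complex, among them the Verschiebung $V$ and the differential $d$.

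The weight pieces of $\mathrm{THH}(\mathbb ZG_\alpha[t])$ form such a tower. We work with it in the Nikolaus–Scholze formalism, where $p$ may divide the order of $\alpha$, so no theorem of [BGKPY] is used as an input.

The new step is to treat $V$ as a variable and pass to the generic point. This replaces the Nil groups by modules of finite length over a discrete valuation ring (§3). One nonzero generic class yields infinitely many Nil classes in two consecutive degrees, the counterparts of $V^kz$ and $dV^kz$ (§4). We construct generic classes in §§5–6, and compute the remaining low degrees in §7.

## 2. Tools

Fix $p$, write $v=v_p$, and let $\mathbb T$ be the circle group. A *cyclotomic spectrum* is a bounded below spectrum $X$ with a $\mathbb T$-action and an equivariant Frobenius $X\to X^{tC_p}$.

Cyclotomic spectra, their homotopy orbits and $\mathrm{TC}$ are implicitly $p$-completed. $K$-theory is nonconnective and is not completed. We say that $X$ has *finite type* if each $\pi_nX$ is a finitely generated $\mathbb Z_p$-module.

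**(T1)** $\mathrm{TC}$ lowers connectivity by at most one, and $\mathrm{TC}/p$ preserves colimits of connective cyclotomic spectra [CMM, Lemma 2.5, Theorem 2.7].

**(T2)** A nullhomotopy of the Frobenius gives $\mathrm{TC}(X)\simeq\Sigma X_{h\mathbb T}$. If instead the Frobenius lifts equivariantly to $X^{hC_p}$, with underlying self-map $\psi$, there is a natural map $\mathrm{TC}(X)\to\Sigma X_{h\mathbb T}$ whose fibre is the fibre of $1-\psi$ [NS, Proposition IV.3.4].

**(T3)** Let a group $Q$ act on a connective ring spectrum $R$. The cyclic bar construction splits over conjugacy classes:
$$\mathrm{THH}(R\rtimes Q)\simeq\bigoplus_{(\gamma)}\mathrm{THH}(R;\gamma)_{hC_Q(\gamma)}.$$
Here $\mathrm{THH}(R;\gamma)$ is THH twisted by $\gamma$. The summands are $\mathbb T$-stable, and the Frobenius takes the $\gamma$-summand to the Tate construction of the $\gamma^p$-summand. The identity summand is the cyclotomic spectrum $\mathrm{THH}(R)_{hQ}$, included by assembly.

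For the trivial action, the $\gamma$-summand is $\mathrm{THH}(R)\otimes (L_\gamma Q)_+$, where $L_\gamma Q$ is the corresponding component of the free loop space of $BQ$ [NS, §IV.3]. If $g$ has order $q$, then
$$(L_g\langle g\rangle)_{h\mathbb T}\to B\mathbb T\quad\text{is the degree }q\text{ self-map of }B\mathbb T. \tag{1}$$
Indeed, its fibre is $B\langle g\rangle$, and the boundary map sends the generator of $\pi_2B\mathbb T$ to $g$.

**(T4)** There is a cyclotomic cofibre sequence $D\to\mathbb Z^{\mathrm{triv}}\to\mathrm{THH}(\mathbb F_p)$, where $D=\mathbb Z_{hC_p}$ has its residual circle action. For every $X$, the spectrum $(X\otimes D)^{t\mathbb T}$ vanishes $p$-adically. Hence $\mathrm{TC}(X\otimes D)\simeq\Sigma(X\otimes D)_{h\mathbb T}$ canonically [AMMN, §2.1].

**(T5)** The fibre of $K^\wedge_p\to\mathrm{TC}$ sends Milnor squares to cartesian squares. It is invariant under nilpotent extensions, and under $R\to\pi_0R$ for connective ring spectra [DGM], [LT1].

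**(T6)** By Bökstedt, $\mathrm{THH}_*(\mathbb F_p)$ is polynomial on a class of degree $2$. The positive homotopy groups of $\mathrm{THH}(\mathbb Z)$ are $\mathbb Z_p/i$ in degree $2i-1$ and zero in even degrees.

For a finite field, $\pi_n(\mathrm{TC}/p)$ has order at most $p$ for all $n$. For the ring of integers in a finite extension of $\mathbb Q_p$, it has order at most $p^2$ for all even $n$. See [HM] and [W2, Theorem VI.7.4].

## 3. Generic topological cyclic homology

Let $A=\mathbb S[V]=\Sigma^\infty_+\mathbb N$. Let $S\subset\mathbb Z[V]$ be the set of polynomials not divisible by $p$. Then
$$\mathcal O=(S^{-1}\mathbb Z[V])^\wedge_p$$
is a discrete valuation ring with uniformizer $p$ and residue field $\mathbb F_p(V)$.

For a connective $A$-module $M$, let $M^\varphi$ denote $M$ with trivial circle action and Frobenius
$$M\xrightarrow{V}M\to M^{hC_p}\to M^{tC_p}.$$
Define
$$\mathcal P(X)=\mathrm{TC}(X\otimes A^\varphi),\qquad \mathcal G(X)=\mathrm{TC}(X\otimes(S^{-1}A)^\varphi).$$
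Subscripts denote homotopy groups. For a ring $R$, write $\mathcal G(R)=\mathcal G(\mathrm{THH}(R))$, and similarly for $\mathcal P$. By (T1),
$$\mathrm{TC}(X\otimes M^\varphi)/p\simeq(\mathcal P(X)/p)\otimes_AM. \tag{2}$$
In particular $\mathcal G(X)=(S^{-1}\mathcal P(X))^\wedge_p$. By (T2), $\mathcal P(X)/V\simeq\Sigma X_{h\mathbb T}$.

**Lemma 3.1.** *Let $X$ have finite type.*

(a) *$\mathcal P_n(X)$ is finitely generated over $\mathbb Z[V]^\wedge_p$, and $\mathcal G_n(X)$ is its base change to $\mathcal O$.*

(b) *If $X$ has finite homotopy groups, then each $\mathcal G_n(X)$ has finite length over $\mathcal O$.*

(c) *If $X$ has null Frobenius, then $\mathcal G_{n+1}(X)=\pi_n(X_{h\mathbb T})\otimes_{\mathbb Z_p}\mathcal O$.*

*Proof.* (a) Put $N=\mathcal P(X)/p$. The spectrum $X/p$ has a cell structure with finitely many cells in each dimension, so tensoring with it preserves products of connective spectra. Homotopy orbits and fixed points preserve uniformly bounded below products, and hence so does $\mathrm{TC}$. By (2), $N\otimes_A-$ preserves products of connective modules.

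We now use the classical product criterion for finite generation. If $E$ is the lowest homotopy group of $N$, then $E\otimes_{\mathbb Z[V]}\mathbb Z[V]^I\to E^I$ is onto for every set $I$. Taking $I=E$ and lifting the tautological element shows that $E$ is finitely generated.

Kill $E$ by attaching finitely many $A$-cells. The cofibre has the same product property, so we can repeat. Thus $N$ has finitely many $A$-cells in each dimension, and its homotopy groups are finitely generated over the noetherian ring $\mathbb Z[V]$.

So $\mathcal P_n(X)$ is derived $p$-complete and finitely generated modulo $p$, hence finitely generated. Its $p$-torsion is therefore bounded, and the formula for $\mathcal G_n(X)$ follows by localizing and completing.

(b) The module $\mathcal P_n(X)/V$ embeds in the finite group $\pi_{n-1}(X_{h\mathbb T})$. By Nakayama's lemma at the prime $(V)$, $\mathcal P_n(X)$ is a torsion module over the domain $\mathbb Z[V]^\wedge_p$. This domain embeds in $\mathcal O$, so (b) follows from (a).

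(c) This follows from (T2). ∎

**Lemma 3.2.** *If $R$ is a finite field, then $\mathcal G(R)=0$. If $R$ is the ring of integers of a number field, then $\mathcal G_n(R)$ is zero for even $n$ and torsion-free for odd $n$.*

*Proof.* By Lemma 3.1(a), it suffices to show $\pi_n(\mathcal G(R)/p)=0$, for all $n$ in the first case and even $n$ in the second.

Suppose not. Then the finitely generated module $\pi_n(\mathcal P(R)/p)$ surjects onto $\mathbb F_p[V]$. Hence for every $f\ge1$, the group $\pi_n(\mathcal P(R)/(p,V^f-1))$ has order at least $p^f$.

Let $\ell\ne p$ be prime. Collapsing the components of the free loop space identifies $\mathrm{THH}(\mathbb S[C_\ell])$ $p$-adically with $(\Sigma^\infty_+C_\ell)^\varphi$, where $V$ acts by the $p$-th power map. An orbit of length $f$ contributes a summand $A/(V^f-1)$. By (2),
$$|\pi_n(\mathrm{TC}(R[C_\ell])/p)|\ge p^\ell.$$

On the other hand, the order of $p$ modulo $\ell$ tends to infinity with $\ell$. So $R[C_\ell]\otimes\mathbb Z_p$ is a product of $o(\ell)$ finite fields, respectively $p$-adic integer rings. This contradicts (T6). ∎

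## 4. From generic classes to Nil classes

Choose $\mathfrak M$ maximal among the $\alpha$-stable orders of $\mathbb QG$ containing $\mathbb ZG$. At each prime, the left order of the radical of $\mathfrak M$ is $\alpha$-stable, so it equals $\mathfrak M$. Hence $\mathfrak M$ is hereditary [Re, §§39–40], and its twisted and untwisted Nil groups vanish. Maximality also shows that $\mathfrak M$ contains the idempotent $\varepsilon_G=|G|^{-1}\sum_{g\in G}g$.

Put
$$X_G=\operatorname{fib}(\mathrm{THH}(\mathbb ZG)\to\mathrm{THH}(\mathfrak M)),\qquad\mathcal N=\mathcal G(X_G).$$
The homotopy groups of $X_G$ are finite, so each $\mathcal N_n$ has finite length. The group $\mathbb Z$ acts on $\mathcal N$ through $\alpha$.

For a ring $R$, let $V$ act on $NK(R)=\operatorname{fib}(K(R[s])\to K(R))$ by $s\mapsto s^p$. The reduced part $T$ of $\mathrm{THH}(\mathbb S[s])$ is the suspension spectrum of a disjoint union of circles, one in each positive weight. Collapsing each circle to a point gives a $V$-linear cyclotomic map
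$$T\longrightarrow\bigoplus_{m\ge1,\ p\nmid m}A^\varphi. \tag{3}$$
Weight $mp^i$ goes to $V^i$ in the $m$-th summand. The cyclotomic trace, followed by (3) and projection to $m=1$, gives a natural $V$-linear map
$$\rho:NK(R)\to\mathcal G(R).$$
Since $NK(\mathfrak M)=0$, this induces a map $NK(\mathbb ZG)\to\mathcal N$, also denoted $\rho$.

**Lemma 4.1.** *There is an $\alpha$-equivariant equivalence $S^{-1}NK(\mathbb ZG)\simeq\bigoplus_{p\nmid m}\mathcal N$ whose first component is induced by $\rho$.*

*Proof.* After inverting $V$, each circle in $T$ becomes a $K(\mathbb Z[1/p],1)$, which is mod $p$ acyclic. So (3) becomes a $p$-adic equivalence. By (T1),
$$S^{-1}\mathrm{TC}(X\otimes T)/p\simeq\bigoplus_{p\nmid m}\mathcal G(X)/p. \tag{4}$$

Choose $c\geq1$ with $c\mathfrak M\subset\mathbb ZG$. Apply (T5) to the Milnor square for this ideal, and then to the radicals of the two finite quotient rings. By Morita invariance, the fibre of
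$$NK(\mathbb ZG)/p\to\mathrm{TC}(X_G\otimes T)/p$$
is built from finitely many shifts of spectra $\mathrm{TC}(\mathrm{THH}(k)\otimes T)/p$, with $k$ a finite field. These vanish after inverting $S$, by (4) and Lemma 3.2.

We obtain a mod $p$ equivalence $S^{-1}NK(\mathbb ZG)\to\bigoplus\mathcal N$. The target is already $p$-complete, since each of its homotopy groups has bounded exponent. Both sides have $p$-power torsion homotopy groups, so the map is an equivalence. ∎

**Proposition 4.2.** *If $p^r\pi_n(\mathcal N_{h\mathbb Z})\neq0$ for some $r\ge0$, then $p^rNK_n(\mathbb ZG,\alpha)_{(p)}$ is infinite.*

*Proof.* **Step 1: a finite quotient.** Let $d_0$ be the order of $\alpha$. For a trivial module $E$ killed by a power of $p$, the map
$$H_i(d_0\mathbb Z;E)\to\{H_i(d_0\mathbb Z/d_0p^b\mathbb Z;E)\}_b$$
is a pro-isomorphism. Indeed, it is eventually an isomorphism for $i\le1$, and for $i\ge2$ the transition maps are eventually divisible by $p$.

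The Hochschild–Serre spectral sequence and the Postnikov tower of $\mathcal N$ then show that $\pi_n(\mathcal N_{h\mathbb Z})\to\{\pi_n(\mathcal N_{h\mathbb Z/d_0p^b})\}_b$ is a pro-isomorphism. Fix $\nu=d_0p^b$ such that
$$\iota:\pi_n(\mathcal N_{h\mathbb Z})\to\pi_n(\mathcal N_{h\mathbb Z/\nu})$$
is injective.

**Step 2: the classes.** By Lemma 4.1, there is $z\in p^r\pi_n(NK(\mathbb ZG)_{h\mathbb Z})$ with $\rho(z)\ne0$. For $R=\mathbb ZG$ or $\mathfrak M$, the element $t^\nu$ is central in $R_\alpha[t^{\pm1}]$. So there is a ring map
$$\theta:R_\alpha[u^{\pm1}][s]\to R_\alpha[t^{\pm1}],\qquad u\mapsto t,\quad s\mapsto t^\nu.$$
Let $K_n^{\rm rel}$ be the relative $K$-group of $\mathbb ZG_\alpha[t^{\pm1}]\to\mathfrak M_\alpha[t^{\pm1}]$. Assembly in the variable $u$, followed by $\theta$, sends $V^kz$ to a class $z_k\in p^rK_n^{\rm rel}$.

**Step 3: the trace.** By (T3), the corresponding relative THH is a sum $\bigoplus_{m\in\mathbb Z}Z_m$ over weights. Each $Z_m$ has finite homotopy groups, because twisted THH of an order has finite type and $\mathbb ZG\to\mathfrak M$ is a rational isomorphism. Let $\nu_0$ be the prime-to-$p$ part of $\nu$, and put
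$$Z'=\bigoplus_{i\ge0}Z_{\nu_0p^i},\qquad Z''=\bigoplus_{i\ge0}Z_{\nu p^i}.$$
Then $Z'$ is a cyclotomic direct summand, and $Z''$ is a cyclotomic subobject of it. The quotient $Z'/Z''$ is a finite extension of spectra $Z_m$ with null Frobenius. By (T2),
$$\ker(\mathrm{TC}_n(Z'')\to\mathrm{TC}_n(Z'))\quad\text{is finite.} \tag{5}$$

The twisted Bass–Heller–Swan theorem [LS] writes $K_n^{\rm rel}$ as the sum of $NK_n(\mathbb ZG,\alpha)$, the image of assembly, and the Nil group for $t^{-1}$. The last two summands have traces in weights $\le0$. It therefore suffices to show that the $z_k$ have infinitely many distinct traces in $\mathrm{TC}_n(Z')$.

**Step 4: detection.** Setting $t^\nu=1$ gives maps $Z_{\nu p^i}\to(X_G)_{h\mathbb Z/\nu}$ compatible with the Frobenius. Placing the $i$-th map in the summand $V^i$ gives a cyclotomic map
$$Z''\to(X_G)_{h\mathbb Z/\nu}\otimes A^\varphi.$$
By (T1), it induces $\kappa:\mathrm{TC}_n(Z'')\to\pi_n(\mathcal N_{h\mathbb Z/\nu})$.

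Let $T'\subset T$ be the summand with weights $1,p,p^2,\dots$. The map $\theta$ takes $(X_G)_{h\mathbb Z}\otimes T'$ into $Z''$, and takes the other weights of $T$ into the complement of $Z'$. So the $T'$-component of the trace of $V^kz$ gives a class $y_k\in\mathrm{TC}_n(Z'')$ lifting the trace of $z_k$ in $\mathrm{TC}_n(Z')$.

Following $\theta$ by $t^\nu=1$ sends $s$ to $1$ and reduces $u$ modulo $u^\nu=1$. Thus the composite
$$(X_G)_{h\mathbb Z}\otimes T'\to Z''\to(X_G)_{h\mathbb Z/\nu}\otimes A^\varphi$$
is the canonical projection tensored with the collapse (3). Hence
$$\kappa(y_k)=V^k\,\iota\rho(z).$$
These elements are distinct, since $\iota\rho(z)\ne0$ and $V^k-V^l$ is a unit of $\mathcal O$ for $k\ne l$. Now (5) finishes the proof. ∎

**Corollary 4.3.** *If $\mathcal N_n$ has nonzero $\alpha$-invariants or nonzero $\alpha$-coinvariants, then $NK_n(\mathbb ZG,\alpha)_{(p)}$ and $NK_{n+1}(\mathbb ZG,\alpha)_{(p)}$ are infinite.*

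*Proof.* The kernel and cokernel of $\alpha-1$ on $\mathcal N_n$ have equal length. The cokernel embeds in $\pi_n(\mathcal N_{h\mathbb Z})$, and the kernel is a quotient of $\pi_{n+1}(\mathcal N_{h\mathbb Z})$. Apply Proposition 4.2 with $r=0$. ∎

## 5. Classes from the trivial representation

The classes constructed here are higher analogues of Swan modules. We detect them with a logarithm, built as in [AMMN] and used in the spirit of the Oliver–Taylor logarithm. Let $b_j$ be the standard generator of $H_{2j}(B\mathbb T)$.

**Lemma 5.1.** *For $X$ of finite type there is a natural isomorphism*
$$\log:\mathcal G_{n+1}(X)[1/p]\cong\pi_n(X_{h\mathbb T})\otimes_{\mathbb Z_p}\mathcal O[1/p]$$
*with the following properties.*

(a) *If $X$ has null Frobenius, then $\log$ is the identification of Lemma 3.1(c).*

(b) *For each $j\ge0$ there is $x_j\in\mathcal G_{2j+1}(\mathbb S)$ with $\log x_j=j!\,p^{j+1}b_j$.*

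*Proof.* Both maps in
$$X\to X\otimes\mathbb Z^{\rm triv}\leftarrow X\otimes D$$
have cofibres with finite homotopy groups. By Lemma 3.1(b), they induce isomorphisms on both functors in the statement. The two functors agree canonically on $X\otimes D$, by (T4). This defines $\log$. A nullhomotopy of the Frobenius of $X$ induces compatible ones on all three terms, which gives (a).

For (b), note that $1-V\in S$. So (T2) gives
$$\mathcal G(\mathbb S)\simeq(\Sigma\Sigma^\infty_+B\mathbb T\otimes S^{-1}A)^\wedge_p.$$
By (T1), $\mathcal G(\mathbb S)\to\mathcal G(\mathbb Z^{\rm triv})$ is the Hurewicz map. Multiplication $(S^2)^j\to B\mathbb T$ sends the fundamental class, which is stably spherical, to $j!\,b_j$. Hence $j!$ times a generator of $\mathcal G_{2j+1}(\mathbb Z^{\rm triv})\cong\mathcal O$ comes from $\mathcal G_{2j+1}(\mathbb S)$.

Since $\mathcal G(\mathbb F_p)=0$, we have $\mathcal G(D)\simeq\mathcal G(\mathbb Z^{\rm triv})$. It remains to compute the effect of $D\to\mathbb Z$ on $\pi_{2j}$ of homotopy orbits.

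This equivariant map is determined by its effect on $\pi_0$, so up to a unit it is $p$ times the augmentation $\mathbb Z_{hC_p}\to\mathbb Z$. On orbits, the augmentation induces $H_{2j}(B\mathbb T)\to H_{2j}(B(\mathbb T/C_p))$, which is multiplication by $p^j$. Rescaling by a unit gives (b). ∎

If $R$ is an order in a semisimple $\mathbb Q$-algebra, then $\mathrm{THH}(R)$ is rationally concentrated in degree zero. Dividing by $b_j$, we regard the logarithm as an isomorphism
$$\mathcal G_{2j+1}(R)[1/p]\cong HH_0(R)\otimes\mathcal O[1/p].$$

**Proposition 5.2.** *Suppose $G$ contains an abelian $p$-subgroup $H$ of exponent $q>1$. For every $j\ge0$, there is an $\alpha$-invariant $\sigma_j\in\mathcal N_{2j}$ whose order $p^r$ satisfies*
$$r\ \ge\ v(|H|)+j\,v(q)-(j+1)-v(j!).$$

*Proof.* Write $\mathfrak M=\mathbb Z\varepsilon_G\times\mathfrak M'$. The automorphism $\alpha$ acts trivially on the first factor. Map $x_j$ into that factor, and let $\sigma_j$ be its image under the boundary map $\mathcal G_{2j+1}(\mathfrak M)\to\mathcal N_{2j}$. It is $\alpha$-invariant.

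Since $p^r\sigma_j=0$, there is $y\in\mathcal G_{2j+1}(\mathbb ZG)$ mapping to $(p^rx_j,0)$. Thus
$$\log y=p^{r+j+1}j!\,\varepsilon_G.$$

Restriction of modules induces a cyclotomic map $\mathrm{THH}(\mathbb ZG)\to\mathrm{THH}(\mathbb ZH)$. On rational $HH_0$ it sends $\varepsilon_G$ to $\varepsilon_H$, because these are the Hattori–Stallings ranks of the trivial representations. So
$$\log(\operatorname{res}y)=p^{r+j+1}j!\,\varepsilon_H. \tag{6}$$

Choose $g\in H$ of order $q$. It generates a direct factor and is not a $p$-th power. By (T3), $\mathrm{THH}(\mathbb Z)\otimes(L_gH)_+$ is a cyclotomic quotient of $\mathrm{THH}(\mathbb ZH)$ with null Frobenius.

Apply Lemma 5.1(a) to this quotient, and then the linearization $\mathrm{THH}(\mathbb Z)\to\mathbb Z$. We find that the coefficient of $g$ in (6), multiplied by $b_j$, lies in the image of
$$H_{2j}((L_gH)_{h\mathbb T};\mathcal O)\to H_{2j}(B\mathbb T;\mathcal O).$$
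A retraction $H\to\langle g\rangle$ and (1) show that this image lies in $q^j\mathcal O\,b_j$. Therefore $p^{r+j+1}j!/|H|\in q^j\mathcal O$, which is the claimed inequality. ∎

For $H=C_{p^2}$ the bound is $j+1-v(j!)$, which is always positive. For $H=C_p\times C_p$ it is $1-v(j!)$, which is positive for $j<p$. The next section treats $j\ge p$.

## 6. Sylow subgroups of exponent $p$

**Lemma 6.1.** *Let $Y$ be $\mathrm{THH}(\mathbb Z)$ with $\mathbb T$ acting through its $p$-th power map. Then $\pi_{2j-1}(Y_{h\mathbb T})\ne0$ for all $j\ge p$.*

*Proof.* By (T6), the first equivariant $k$-invariant of $\mathrm{THH}(\mathbb Z)$ lies in
$$H^{2p}(H\mathbb Z\otimes B\mathbb T_+;\mathbb F_p)=\bigoplus_iH^{2p-2i}(H\mathbb Z;\mathbb F_p)\otimes H^{2i}(B\mathbb T;\mathbb F_p).$$
Its component with $i=0$ vanishes, because $\mathrm{THH}(\mathbb Z)$ is nonequivariantly an $H\mathbb Z$-module. Pullback along the degree $p$ map of $B\mathbb T$ kills the other components. So there is an equivariant map $Y\to\Sigma^{2p-1}\mathbb F_p$ that is an isomorphism on $\pi_{2p-1}$.

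The fibre of its restriction to $\tau_{\ge1}Y$ has only odd homotopy groups, and so do the homotopy orbits of that fibre. Hence the composite
$$\pi_{2j-1}((\tau_{\ge1}Y)_{h\mathbb T})\to\pi_{2j-1}(Y_{h\mathbb T})\to H_{2j-2p}(B\mathbb T;\mathbb F_p)$$
is onto. The target is nonzero for $j\geq p$. ∎

We use the following theorem of Fleischmann, Janiszczak and Lempken [FJL].

> If $p$ divides $|G|$, there is $x\in G$ whose $p$-part does not lie in the commutator subgroup of $C_G(x)$.

When the Sylow $p$-subgroup is abelian, any $x$ of order $p$ works, by transfer from $C_G(x)$ to a Sylow subgroup.

**Proposition 6.2.** *Suppose $p$ divides $|G|$ and $G$ has no element of order $p^2$. Then $\mathcal N_{2j}$ has nonzero $\alpha$-coinvariants for every $j\ge p$.*

*Proof.* **Step 1: reduction.** Let $\beta$ be the prime-to-$p$ part of $\alpha$, and put $\widetilde G=G\rtimes\langle\beta\rangle$. It suffices to show that
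$$\mathcal N_{2j}\to\mathcal G_{2j}(\mathbb ZG)\to\mathcal G_{2j}(\mathbb Z\widetilde G) \tag{7}$$
is nonzero. Indeed, $\beta$ is inner in $\widetilde G$, so (7) factors through the $\beta$-coinvariants. On this finite length module $\alpha$ has $p$-power order, so $\alpha-1$ is nilpotent.

Choose $x\in G$ as in [FJL]. Write $x=gh$, where $g$ is its $p$-part and $h$ its prime-to-$p$ part. The index of $C_G(x)$ in $C=C_{\widetilde G}(x)$ is prime to $p$. The transfer $C\to C_G(x)^{\rm ab}$ raises the central element $g$ to that index, so $g$ is nontrivial in $C^{\rm ab}$. The $p$-part of $C^{\rm ab}$ is elementary abelian, so there is a retraction $C\to\langle g\rangle$. It sends $x$ to $g$.

The composite
$$L_x\langle x\rangle\to L_x\widetilde G\simeq L_xC\to L_g\langle g\rangle \tag{8}$$
is therefore $\mathbb T$-equivariant and a $p$-adic equivalence.

**Step 2: a quotient with null Frobenius.** Let $H\le\widetilde G$. Every $p$-th power in $H$ has order prime to $p$. So the summands of $\mathrm{THH}(\mathbb ZH)$ indexed by elements of order prime to $p$ form a cyclotomic subobject, and the quotient $U(H)$ has null Frobenius. This is natural for inclusions. By Lemma 3.1(c),
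$$\mathcal G_{2j}(U(H))=\bigoplus_{(y),\ p\mid\operatorname{ord}(y)}\pi_{2j-1}\big((\mathrm{THH}(\mathbb Z)\otimes(L_yH)_+)_{h\mathbb T}\big)\otimes\mathcal O.$$
For $H=\langle x\rangle$, the $x$-summand is nonzero by (1) and Lemma 6.1. Choose a nonzero element $\xi$ in it. By (8), $\xi$ has nonzero image in $\mathcal G_{2j}(U(\widetilde G))$.

**Step 3: lifting $\xi$.** For $H=\langle x\rangle$, applying $\mathcal G$ to the subobject of Step 2 gives $\mathcal G(\mathbb Z\langle h\rangle)\otimes B\langle g\rangle_+$, by (T1). The order $\mathbb Z\langle h\rangle$ is maximal at $p$. So by Lemma 3.2, $\mathcal G_*(\mathbb Z\langle h\rangle)$ is torsion-free and concentrated in odd degrees.

The reduced homology of $B\langle g\rangle$ with torsion-free coefficients lies in odd degrees. Thus the odd homotopy of $\mathcal G(\mathbb Z\langle h\rangle)\otimes B\langle g\rangle_+$ is just $\mathcal G_*(\mathbb Z\langle h\rangle)$. This injects into $\mathcal G_*(\mathbb Z\langle x\rangle)$, because $\langle h\rangle$ is a retract of $\langle x\rangle$. By the long exact sequence, $\xi$ lifts to some $\tilde\xi\in\mathcal G_{2j}(\mathbb Z\langle x\rangle)$.

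By Lemma 3.2, $\mathcal G_{2j}$ vanishes on the maximal order of $\mathbb Q\langle x\rangle$. Lemma 4.1 for the group $\langle x\rangle$ therefore gives $f\in S$ and $z\in NK_{2j}(\mathbb Z\langle x\rangle)$ with $\rho(z)=f\tilde\xi$. Push $z$ forward to $NK_{2j}(\mathbb ZG)$ and apply $\rho$. By naturality, the resulting element of $\mathcal N_{2j}$ has nonzero image under (7). ∎

## 7. Sylow subgroups of order $p$

Suppose $|P|=p$, and let $W$ and $\omega$ be as in §1. The projection $\Gamma\to\mathbb Z$ induces a degree map on $W$. Its kernel is finite of order prime to $p$.

For $w\geq1$, let $I_w$ be the set of conjugacy classes of positive-degree elements $\gamma\in W$ such that $\omega(\gamma)=1$ and $\omega^w$ is trivial on $C_W(\gamma)$.

**Proposition 7.1.** *For $0\le n<2p$,*
$$NK_n(\mathbb ZG,\alpha)_{(p)}\cong\bigoplus_{1\le w\le n/2}\ \bigoplus_{I_w}\mathbb F_p.$$

*Proof.* Put $k=\mathbb Z_{(p)}$. By [Gr], the left side is $NK_n(kG,\alpha)$.

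**Step 1: we may assume $P$ is normal.** Changing $\alpha$ by an inner automorphism changes neither $\Gamma$ nor the graded ring $kG_\alpha[t]$. So assume $\alpha(P)=P$, and put $H=N_G(P)$. Since $[G:H]$ is prime to $p$, there are $\alpha$-equivariant bimodule decompositions
$$kG=kH\oplus Q_1,\qquad kG\otimes_{kH}kG=kG\oplus Q_2.$$
The $kH$-bimodule $Q_1$ is projective, because $P\times P$ acts freely on $G\setminus H$. The $kG$-bimodule $Q_2$ is induced from the module $\ker(k[G/H]\to k)$ over the diagonal subgroup. This module is free over $kP$, so $Q_2$ is projective too.

Let $Q$ be one of these bimodules, over $R=kH$ or $kG$. With $t$ acting diagonally, $Q\otimes_R-$ is an exact functor on finitely generated $R_\alpha[t]$-modules. Its values have projective dimension at most one over $R$, hence finite projective dimension over $R_\alpha[t]$. So its effect on $K_n(R_\alpha[t])$ factors through $G_n(R_\alpha[t])$.

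By homotopy invariance [Q, §6], derived reduction modulo $t$ is an isomorphism $G_n(R_\alpha[t])\to G_n(R)$. So the Nil group maps to zero in $G_n(R_\alpha[t])$. Thus $Q_1$ and $Q_2$ act by zero on Nil groups, and induction and restriction are mutually inverse on them. We may replace $G$ by $H$.

Now $\Gamma=P\rtimes W$, since $H^2(W;P)=0$.

**Step 2: the Rim square.** Land and Tamme attach a connective ring spectrum to each Milnor square, functorially [LT1]. Replacing the last corner by this ring spectrum makes the $K$-theory square cartesian. Its underlying bimodule is the derived tensor product of the two middle corners over the first.

For $\mathbb ZP=\mathbb Z\times_{\mathbb F_p}\mathbb Z[\zeta_p]$, its homotopy ring is $\mathbb F_p[\tau]$ with $|\tau|=2$ [LT2, Introduction]. Since
$$\operatorname{Tor}_2^{\mathbb ZP}(\mathbb Z,\mathbb Z[\zeta_p])\cong H_1(P;\mathbb Z),$$
an element $a\in\operatorname{Aut}(P)$ sends $\tau$ to $a\tau$.

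Let $W^+\subset W$ be the monoid of elements of nonnegative degree. Localize the square at $p$ and take its crossed product with $W^+$. The first corner becomes $kG_\alpha[t]$. The other three are twisted polynomial rings over regular noetherian rings, so their Nil terms vanish.

By naturality and the bimodule formula, the Land–Tamme ring $\mathcal B$ of this square has
$$\pi_*\mathcal B=\mathbb F_p[\tau]\rtimes W^+,$$
with $W^+$ acting through $\omega$. By (T5),
$$\Sigma NK(kG,\alpha)^\wedge_p\simeq\mathrm{TC}(F^1), \tag{9}$$
where $F^1$ is the part of $\operatorname{fib}(\mathrm{THH}(\mathcal B)\to\mathrm{THH}(\pi_0\mathcal B))$ that is reduced with respect to $t\mapsto0$.

**Step 3: a filtration.** Filter $\mathcal B$ by $\tau_{\ge2w}\mathcal B$. The theory of filtered THH [AMMN, Appendix A] gives a descending cyclotomic filtration $F^w$ of $F^1$. Here $F^w$ is $2w$-connective. The Frobenius multiplies filtration by $p$, so each graded piece $\mathrm{gr}^w$ has null Frobenius.

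The associated graded of $\mathcal B$ is the tensor algebra on $\Sigma^2\pi_2\mathcal B$ over $\pi_0\mathcal B$, since the canonical map from that tensor algebra is an isomorphism on homotopy. So it is $\mathbb F_p[\tau]\rtimes W^+$ as a ring spectrum. Passing from $W^+$ to $W$ does not change THH in positive $t$-degree. By (T3),
$$\mathrm{gr}^w\simeq\bigoplus_{(\gamma),\ \deg\gamma>0}\big(\mathrm{THH}(\mathbb F_p[\tau];\gamma)_w\big)_{hC_W(\gamma)}, \tag{10}$$
where the subscript $w$ denotes the weight in $\tau$. As for any tensor algebra, the circle action in weight $w$ is induced from $C_w$, compatibly with this decomposition.

By (T1) and (T2), each homotopy group of $\mathrm{TC}(F^1)$ has bounded $p$-power exponent. Since the Nil groups are $p$-power torsion, the completion in (9) can be dropped. Moreover $\mathrm{TC}(F^p)$ is $(2p+1)$-connective. So for $n<2p$ only the weights $1\le w\le p-1$ matter, and weight $w$ contributes $\pi_n((\mathrm{gr}^w)_{h\mathbb T})$ to the spectral sequence for $NK_n$.

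**Step 4: the graded pieces.** Let $1\le w\le p-1$. The two-term bimodule resolution of a free algebra identifies $\mathrm{THH}(\mathbb F_p[\tau];\gamma)_w$ with the cofibre of $1-\omega(\gamma)$ on $\Sigma^{2w}\mathrm{THH}(\mathbb F_p)$. It vanishes if $\omega(\gamma)\ne1$. Otherwise it has one copy of $\mathbb F_p$ in each degree $\ge2w$, on which $C_W(\gamma)$ acts through $\omega^w$.

The group $C_W(\gamma)$ has a finite normal subgroup of order prime to $p$ with quotient $\mathbb Z$. Its homology with coefficients in $\omega^w$ is $H_*(S^1;\mathbb F_p)$ if this character is trivial, and is zero otherwise. So the nonzero summands of (10) are indexed by $I_w$. Their homotopy groups have lengths $1,2,2,2,\dots$, starting in degree $2w$.

If a $p$-complete $\mathbb T$-spectrum $E$ is induced from a subgroup of order prime to $p$, then
$$\pi_nE\cong\pi_n(E_{h\mathbb T})\oplus\pi_{n-1}(E_{h\mathbb T}).$$
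Hence $\pi_n((\mathrm{gr}^w)_{h\mathbb T})$ is $\bigoplus_{I_w}\mathbb F_p$ for $n\ge2w$, and is zero for $n<2w$.

Finally, $a\in\operatorname{Aut}(P)$ acts on $P\rtimes W^+$ fixing $W^+$. It acts on the weight $w$ groups by $a^w$. These characters are distinct for $1\le w\le p-1$, so there are no differentials or extensions between these weights. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** The cases $n<0$ and $p\nmid|G|$ were recalled in §1. Let $n\in\{2j,2j+1\}$ with $j\ge0$.

Suppose $p^2$ divides $|G|$. If $G$ has an element of order $p^2$, apply Proposition 5.2 with $H=C_{p^2}$. Otherwise $G$ contains $C_p\times C_p$, and we apply Proposition 5.2 for $j<p$ and Proposition 6.2 for $j\ge p$. In each case, Corollary 4.3 shows that the Nil group is infinite.

Suppose $|P|=p$. For $n\ge2p$, apply Proposition 6.2 and Corollary 4.3. For $n<2p$, apply Proposition 7.1. By definition, $e_p$ is the least $w$ with $I_w\neq\emptyset$. A nonempty $I_w$ is infinite, because we may multiply $\gamma$ by central elements of $\Gamma$ of arbitrarily large degree. ∎

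**Proof of Corollary B.** Part 1 holds because $e_p=0$ exactly when $p^2$ divides $|G|$.

For part 2, let $p$ be the smallest prime dividing $|G|$, and take $\Gamma=G\times\mathbb Z$. If $|P|=p$, the image of $\omega$ has order dividing $\gcd(p-1,|G|)=1$. So in all cases $e_p\le1$. ∎

**Proof of Theorem C.** Proposition 5.2 with $H=C_{p^a}$ gives an invariant element of $\mathcal N_{2j}$ of at least the stated order. It lifts to $\pi_{2j+1}(\mathcal N_{h\mathbb Z})$. When $\alpha=\mathrm{id}$, the module $\mathcal N_{2j}$ also embeds in $\pi_{2j}(\mathcal N_{h\mathbb Z})$. Apply Proposition 4.2. ∎

**Proof of Corollary D.** The $K$-groups of integral group rings of finite groups are finitely generated; see [Ku] for the higher degrees. So for infinite virtually cyclic $\Delta$, the group $K_n(\mathbb Z\Delta)$ is the sum of a finitely generated group and a Nil term.

If $\Delta=\Gamma$, the Nil term is $NK_n(\mathbb ZG,\alpha)\oplus NK_n(\mathbb ZG,\alpha^{-1})$ [LS]. Otherwise $\Gamma$ has index two, and the Nil term is $NK_n(\mathbb ZG,\alpha)$ [DKR]. Theorem A gives part 1.

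For hyperbolic $\Delta$, the group $K_n(\mathbb Z\Delta)$ is the sum of $H_n^\Delta(\underline E\Delta;\mathbf K_{\mathbb Z})$ and the Nil terms of the maximal infinite virtually cyclic subgroups, taken up to conjugacy [LR]. The first summand is finitely generated, since $\underline E\Delta$ has a cocompact model.

For $n=0$ or $1$, Corollary B shows that finite generation fails exactly when one of these subgroups has a finite normal subgroup of order divisible by some $p^2$. In that case, a subgroup of order $p^2$ is centralized by an element of infinite order. Conversely, suppose $|H|=p^2$ and $H\times\mathbb Z$ lies in a maximal virtually cyclic subgroup. The image of $H$ in its quotient $\mathbb Z$ or $D_\infty$ commutes with an element of infinite order, so it is trivial. Hence $H$ lies in the finite normal kernel.

Finally, $\mathrm{Wh}(\Delta)$ and $\widetilde K_0(\mathbb Z\Delta)$ are quotients of $K_1$ and $K_0$ by finitely generated subgroups. ∎
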